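# Oka's principle on Stein laminations

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification (2020):* 32Q56, 32E10, 32L05, 32W05, 37F75

## Introduction

The *Oka principle* asserts that many analytic problems on a Stein manifold can be solved as soon as they can be solved continuously. Oka [Oka] proved it for the second Cousin problem, and Grauert [Gra] for principal bundles. Gromov [Gr1] extended it to sections of holomorphic submersions which admit sprays locally over the base, and a complete proof of his theorem was given by Forstnerič and Prezelj [FP]. Forstnerič [Fo1] later identified the manifolds, now called *Oka manifolds*, which can serve as targets. They have recently been characterized by a local condition [ADG].

Much less is known when the source is complex only in some directions. Examples are Levi-flat CR manifolds, families of Stein manifolds, and the spaces which carry bounded or almost periodic functions on coverings of Stein manifolds. All of these are laminations by complex manifolds.

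Linear problems were studied in special cases by Gigante and Tomassini [GT] and by Brudnyi and Kinzebulatov [BK]. Mongodi and Tomassini [MT] began the study of the Oka principle for CR bundles on Levi-flat manifolds. The closest nonlinear results are those of Forstnerič [Fo3] and of Forstnerič and Sigurðardóttir [FS]. They concern maps into an Oka manifold from families of Stein structures on a fixed smooth manifold, so the leaves are closed and mutually diffeomorphic.

In this paper we prove the parametric Oka principle on *every* lamination which has an exhaustion function that is strongly plurisubharmonic along the leaves (Theorems 1.3 and 1.7). The leaves may be dense, may have holonomy and may change their topological type. The transversals may be infinite dimensional. The theorem covers submersions with local sprays, and bundles with Oka fibers and arbitrary structure group.

Laminations also simplify the classical theory. The patching scheme of [FP] keeps track of local sections, homotopies between them, homotopies between these homotopies, and so on. Such data amount to a single holomorphic section over a larger lamination $X\times\mathbb R^d$, and we remove the real variables one at a time. For a Stein manifold this gives a new proof of Gromov's theorem.

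The result enlarges the class of sources, not the class of targets. It does not settle any of the old conjectures of the subject, such as the embedding problem for open Riemann surfaces in $\mathbb C^2$. Our sections are only continuous in the transverse directions, and we prove nothing about higher transverse regularity.

## 1. The results.

A *lamination* is a second countable, locally compact Hausdorff space $X$ with an atlas of charts onto sets $D\times T$, where $D\subset\mathbb C^n$ is a ball and $T$ is a locally compact space. The transition maps must locally have the form
$$(z,t)\mapsto (z'(z,t),\,t'(t)),$$
with $z'$ continuous, and holomorphic in $z$. The sets $D\times\{t\}$ are the *plaques*, and they fit together into *leaves*.

A continuous map of laminations is *holomorphic* if it locally has the same form. A continuous function is *plurisubharmonic* (psh) if it is so on each plaque. We write $\mathcal O(X)$ for the Fréchet algebra of holomorphic functions. Holomorphic bundles are defined by holomorphic transition maps. In products such as $X\times[0,1]$ and $X\times\mathbb R^d$ the second factor is transverse, while in $X\times\mathbb C^k$ it is part of the leaves.

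**1.1 Definition.** A lamination $X$ is *Stein* if it has a continuous exhaustion function $\rho$ which is strongly psh. This means that near each point there are a chart and a number $c>0$ such that $\rho(z,t)-c|z|^2$ is psh.

*Example 1.* The following laminations are Stein.

(a) A Levi-flat CR manifold with a $\mathcal C^2$ exhaustion function whose Levi form is positive along the leaves. It need not be real-analytic or embedded.

(b) The set $\{\psi<0\}\subset S\times T$, where $S$ is a Stein manifold and $\psi$ is continuous on $S\times T$ and psh in the first variable. Its slices may change their topology.

(c) A flat bundle with compact fiber over a Stein manifold.

**1.2 Definition.** A holomorphic map $h\colon Z\to X$ of laminations is a *submersion* if each point of $Z$ has a neighborhood which is isomorphic over $X$ to $U\times D$, with $U\subset X$ open and $D\subset\mathbb C^m$ a ball. We write $Z_x=h^{-1}(x)$ and denote the vertical tangent bundle by $VT$.

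A *spray* on $Z$ is a holomorphic vector bundle $E\to Z$ with a holomorphic map $s\colon E\to Z$ such that $s(0_z)=z$ and $s$ maps $E_z$ into $Z_{h(z)}$, submersively at $0_z$.

A complex manifold $Y$ is *Oka* if every holomorphic map to $Y$ from a neighborhood of a compact convex set in any $\mathbb C^N$ can be approximated on that set by entire maps.

**1.3 Theorem.** *Let $h\colon Z\to X$ be a submersion onto a Stein lamination. Assume that each point of $X$ has an open neighborhood $U$ such that one of the following holds:*

*(i) $h^{-1}(U)\to U$ admits a spray;*

*(ii) $h^{-1}(U)$ is isomorphic over $U$ to $U\times Y$, with $Y$ an Oka manifold.*

*Then the inclusion of the space of holomorphic sections of $h$ into the space of continuous sections is a weak homotopy equivalence.*

Both spaces carry the compact-open topology. When $X$ is a manifold, case (i) is Theorem 1.2 of [FP].

**1.4 Corollary.** *Every continuous map from a Stein lamination to an Oka manifold is homotopic to a holomorphic map. Homotopic holomorphic maps are homotopic through holomorphic maps.*

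**1.5 Corollary.** *Let $X$ be a Stein lamination and $G$ a complex Lie group. Holomorphic principal $G$-bundles on $X$ which are topologically isomorphic are holomorphically isomorphic. If $X$ has finite covering dimension, every complex vector bundle on $X$ has a holomorphic structure, unique up to isomorphism.*

*Proof.* Isomorphisms are sections of a bundle with fiber $G$, and the exponential map gives local sprays. In finite dimension every vector bundle is induced by a map to a Grassmannian, to which Corollary 1.4 applies. ∎

Let $\widetilde S\to S$ be a Galois covering with deck group $\Gamma$. Call a continuous map $f\colon\widetilde S\to Y$ *normal* if the set of translates $f\circ\gamma$ ($\gamma\in\Gamma$) is relatively compact in $\mathcal C(\widetilde S,Y)$.

**1.6 Corollary.** *If $S$ is Stein and $Y$ is Oka, every normal continuous map $\widetilde S\to Y$ is homotopic through normal maps to a normal holomorphic map.*

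*Proof.* Let $T$ be the closure of the set of translates of $f$. Let $\Gamma$ act on $\widetilde S\times T$ by $\gamma(x,g)=(\gamma x,g\circ\gamma^{-1})$. The quotient is a Stein lamination, and the map $F_0(x,g)=g(x)$ descends to it. Let $F_t$ be a homotopy from $F_0$ to a holomorphic map on the quotient. The translate of $F_t(\cdot,f)$ by $\gamma$ is $F_t(\cdot,f\circ\gamma)$, so $F_t(\cdot,f)$ is normal. ∎

*Example 2.* It is not enough to assume that the leaves are Stein. Foliate a complex two-torus by dense parallel copies of $\mathbb C$. Every holomorphic function on this lamination is constant, but there are continuous maps to $\mathbb C^*$ which are not null-homotopic.

We shall prove a version of Theorem 1.3 with approximation. A compact set $K\subset X$ is *P-convex* if $K=\{\psi\le0\}$ for a continuous psh function $\psi$ on $X$. A *transverse function* is a continuous real function which is constant on the leaves. We fix a complete metric $d$ on $Z$.

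**1.7 Theorem.** *Let $h\colon Z\to X$ be as in Theorem 1.3. Let $K\subset X$ be P-convex, and let $\tau$ be a transverse function. Let $f$ be a continuous section which is holomorphic near $K$ and on $\{\tau<1\}$. For every $\epsilon>0$ there is a homotopy of continuous sections $f_t$ $(0\le t\le1)$ such that*

*(i) $f_0=f$ and $f_1$ is holomorphic on $X$;*

*(ii) $f_t=f$ on $\{\tau\le0\}$ for all $t$;*

*(iii) all $f_t$ are holomorphic on a fixed neighborhood of $K$, and $d(f_t,f)<\epsilon$ on $K$.*

*Theorem 1.7 implies Theorem 1.3.* Let $P\subset\mathbb R^k$ be the closed unit ball. Consider a family of continuous sections parametrized by $p\in P$, holomorphic for $|p|=1$. After a radial reparametrization it is holomorphic for $|p|\ge1/2$. Apply Theorem 1.7 on $X\times P$ with $K=\emptyset$ and $\tau=2(1-|p|)$. This deforms the family, relative to $\partial P$, into a family of holomorphic sections. ∎

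Section 2 explains the plan of the proof. Section 3 contains the linear theory, and section 4 a gluing result. Sections 5 and 6 treat the two local hypotheses, and section 7 completes the proof.

## 2. Outline of the proof of the main theorem.

From now on $X$ is Stein. Let $K\subset L$ be P-convex sets.

A *section on $(K,L)$* is a continuous section near $L$ which is holomorphic near $K$. A *$K$-homotopy* is a homotopy of sections on a fixed neighborhood of $L$, all holomorphic on a fixed neighborhood of $K$.

A section $f$ on $(K,L)$ is *deformable* if some $K$-homotopy joins it to a section holomorphic near $L$. It is *approximable* if such homotopies can be chosen arbitrarily close to $f$ on $K$.

If $f$ is defined on all of $X$, a homotopy $f_t$ near $L$ extends to $X$ as $f_{t\chi(x)}(x)$, where $\chi$ is a cut-off function equal to 1 near $L$.

Our aim is to show that every section on $(K,L)$ is approximable. When there is a spray, we first show that deformable sections are approximable (Lemma 5.2). We then write a continuous section, up to homotopy, as
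$$F(x,u_1(x),\dots,u_d(x)),$$
where $F$ is holomorphic on an open set in $X\times\mathbb R^d$ and the $u_j$ are real parts of holomorphic functions. One gluing removes one variable $u_j$ (Lemma 5.3). For an Oka target we instead factor the problem through a Stein domain in some $\mathbb C^N$. Finally we pass from $K$ to $L$ by attaching finitely many small caps.

We shall use four elementary facts.

**(C1)** If $K=\{\psi\le0\}$ is P-convex, we may replace $\psi$ by $\max(\psi,\rho-c)$ with $c$ large, and so assume that $\psi$ is an exhaustion. The sets $\{\psi\le\epsilon\}$ then form a basis of P-convex neighborhoods of $K$. The sets $\{\psi<\epsilon\}$ are Stein, with exhaustion $\rho+1/(\epsilon-\psi)$.

**(C2)** Finite intersections of P-convex sets are P-convex. If $\Phi\in\mathcal O(X)^N$ and $\Sigma\subset\mathbb C^N$ is compact and polynomially convex, then $K\cap\Phi^{-1}(\Sigma)$ is P-convex. Indeed, $\Sigma$ is the zero set of a continuous nonnegative psh function. In particular, $K\cap\{\operatorname{Re}\Phi\in J\}$ is P-convex if $\Phi\in\mathcal O(X)$ and $J\subset\mathbb R$ is a finite union of closed intervals.

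**(C3)** If $A=\{\psi_1\le0\}\subset L=\{\psi_2\le0\}$ and $\tau$ is transverse, then $A\cup(L\cap\{\tau\le c\})$ is P-convex. It is defined by $\max(\psi_2,(\tau-c)^+\psi_1^+)$.

**(C4)** Suppose that $L\cap\{\tau\le c\}\subset K$, and let $f_t$ be a $K$-homotopy with $f_1$ holomorphic near $L$. Choose $c<c'<c''$ so that all $f_t$ are holomorphic on a fixed neighborhood of $L\cap\{\tau\le c''\}$. Choose a continuous $\beta\colon\mathbb R\to[0,1]$ which is 0 on $(-\infty,c']$ and 1 on $[c'',\infty)$. Then $f_{t\beta(\tau)}$ is a $K$-homotopy ending at a section holomorphic near $L$, and it is stationary on $\{\tau\le c'\}$. Approximation on $K$ is preserved.

## 3. The $\bar\partial$-equation on a Stein lamination.

Large weights were used to construct sections on compact laminations in [Gr3], [OS] and [Der]. In our situation it suffices to patch the solution operators on single plaques.

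Cut-off functions will be smooth on the leaves, with all leafwise derivatives continuous on $X$. Partitions of unity of this kind exist [MS, Chapter II].

Let $E\to X$ be a holomorphic vector bundle. Let $\mathcal L^q$ be the space of $E$-valued leafwise $(0,q)$-forms which are given in each chart by a continuous map $T\to L^2_{\rm loc}(D)$. The operator $\bar\partial$ acts on each plaque in the sense of distributions. By the Cauchy estimates, the $\bar\partial$-closed elements of $\mathcal L^0$ are the holomorphic sections.

Choose a locally finite family of compact boxes $Q_i=\bar B\times T_i$ $(i\ge1)$, with $B$ a ball, whose interiors cover $X$. Each box should lie in a chart over which $E$ is trivial. For a continuous function $\varphi$ put
$$\|\alpha\|_{i,\varphi}^2=\sup_{t\in T_i}\int_B|\alpha(z,t)|^2e^{-\varphi(z,t)}\,dV(z),\qquad \|\alpha\|_\varphi=\sup_i\|\alpha\|_{i,\varphi}.$$

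**3.1 Theorem.** *There is a continuous psh function $\varphi_0$ with the following property. Let $\varphi=\varphi_0+\psi$ with $\psi$ continuous and psh. If $\alpha\in\mathcal L^1$, $\bar\partial\alpha=0$ and $\|\alpha\|_\varphi<\infty$, then there is a $v\in\mathcal L^0$ with*
$$\bar\partial v=\alpha,\qquad \|v\|_\varphi\le\|\alpha\|_\varphi.$$
*In particular, every $\bar\partial$-closed $\alpha\in\mathcal L^1$ is exact.*

*Proof.* Suppose that $\varphi-m_i|z|^2$ is psh near $Q_i$. By Hörmander's estimate [Hör, Lemma 4.4.1], every $\bar\partial$-closed $L^2$ form $g$ of positive degree on $B$ has a $\bar\partial$-primitive of norm at most $2m_i^{-1/2}\|g\|$. Here the norms have weight $e^{-\varphi(\cdot,t)}$, and the cited lemma is applied to a smooth uniform approximation of $\varphi(\cdot,t)$.

Let $P$ be the unweighted orthogonal projection onto the $\bar\partial$-closed forms on $B$, and let $P_t$ be the weighted one. If $w_t$ denotes multiplication by $e^{-\varphi(\cdot,t)}$, then
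$$P_t=(Pw_t|_{\ker\bar\partial})^{-1}Pw_t.$$
Thus $P_t$ is norm continuous in $t$.

Fix a bounded right inverse $S$ of $\bar\partial$ on closed forms, and set $G_{i,t}=(I-P_t)SP_t$. This operator assigns to $g$ the least primitive of $P_tg$. It is continuous in $t$ and has weighted norm at most $2m_i^{-1/2}$. If $g$ is a $(0,1)$-form with $g$ and $\bar\partial g$ in $L^2$, then $\bar\partial G_{i,t}g=P_tg$ and $G_{i,t}\bar\partial g=(I-P_t)g$. Writing $G_i$ for the family, we get
$$g=\bar\partial G_ig+G_i\bar\partial g.\tag{3.1}$$

Choose a partition of unity $\chi_i$ and cut-off functions $\eta_i$, supported in the interior of $Q_i$, with $\eta_i=1$ on $\operatorname{supp}\chi_i$. For closed $\alpha$ set
$$H\alpha=\sum_i\eta_iG_i(\chi_i\alpha),\qquad R\alpha=\sum_i\bigl(\eta_iG_i(\bar\partial\chi_i\wedge\alpha)-G_i(\chi_i\alpha)\,\bar\partial\eta_i\bigr).$$
By (3.1) we have $\bar\partial H\alpha=\alpha-R\alpha$. In particular $R\alpha$ is closed.

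A form $g$ supported in $Q_i$ satisfies $\|g\|_\varphi\le C_i\|g\|_{i,\varphi}$, with $C_i$ independent of $\varphi$. Indeed, $Q_i$ meets finitely many boxes $Q_j$. Each compact set $Q_i\cap Q_j$ is covered by finitely many small boxes on which the transition map sends plaques into plaques, with bounded derivatives.

Hence the $i$-th terms of $H\alpha$ and $R\alpha$ have norm at most $C_i'm_i^{-1/2}\|\alpha\|_\varphi$, with $C_i'$ independent of $\varphi$. Choose $m_i$ so that $C_i'm_i^{-1/2}\le2^{-i-1}$. Take $\varphi_0=\lambda(\rho)$, with $\lambda$ convex and increasing so fast that $\varphi_0-m_i|z|^2$ is psh near $Q_i$ for every $i$. Then $H$ and $R$ have norm at most $1/2$ for each $\varphi=\varphi_0+\psi$, and
$$v=\sum_{k\ge0}HR^k\alpha$$
is the required solution.

For the last assertion, take for $\psi$ a rapidly increasing convex function of $\rho$. ∎

**3.2 Corollary.** *Let $K\subset X$ be P-convex.*

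*(a) Holomorphic sections of $E$ near $K$ can be approximated uniformly on $K$ by global ones.*

*(b) Global sections span every fiber of $E$, and $\mathcal O(X)$ separates points.*

*(c) Every surjective holomorphic map of vector bundles on $X$ has a holomorphic right inverse.*

*(d) If $\Phi\in\mathcal O(X)^N$ and $a\notin\Phi(K)$, there are $g_j\in\mathcal O(X)$ with $|1-\sum_j(\Phi_j-a_j)g_j|<1/2$ on $K$.*

*(e) If $\Phi\in\mathcal O(X)$ and $D\subset\mathbb C$ is open, the map $\mathcal O(X\times D)\to\mathcal O(\Phi^{-1}(D))$ given by $\tilde c\mapsto\tilde c(x,\Phi(x))$ is surjective and open.*

*Proof.* (a) Let $K=\{\psi\le0\}$ and let $g$ be a section near $K$. Choose a cut-off function $\chi$ equal to 1 near $K$, with compact support in the domain of $g$. For some $\epsilon>0$ we have $\psi\ge2\epsilon$ on the support of $\bar\partial\chi$.

Solve $\bar\partial v_k=g\bar\partial\chi$ with weight $\varphi_0+k\psi$. On the set $\{\psi<\epsilon\}\cap\operatorname{supp}\chi$, the squared $L^2$ norms of $v_k$ on the plaques are uniformly $O(e^{-k\epsilon})$. The $v_k$ are holomorphic on a fixed neighborhood of $K$, so they tend to zero uniformly on $K$. Thus the holomorphic sections $\chi g-v_k$ converge to $g$ on $K$.

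(b) Given $x\ne y$, take disjoint charts around them, with $z=0$ at these points. In each chart consider the function
$$\theta_1(z)\theta_2(t)\log(|z|^2+\delta),$$
where $\theta_1,\theta_2$ are compactly supported cut-off functions equal to 1 near the center. Its Levi form is bounded below uniformly in $\delta\in(0,1)$.

Add the two functions to $A(\rho-\min\rho)+1$, with $A$ large. The sum $\psi$ is psh. For small $\delta$, the compact set $\{\psi\le0\}$ contains $x$ and $y$ and lies in the union of the two charts. Now apply (a).

(c) A partition of unity gives a right inverse which is smooth on the leaves. Its $\bar\partial$ takes values in the bundle of homomorphisms into the kernel. Correct it by Theorem 3.1.

(d) Apply (c) to the map $(g_j)\mapsto\sum(\Phi_j-a_j)g_j$ on a Stein neighborhood of $K$, and then apply (a).

(e) The graph of $\Phi$ over $\Phi^{-1}(D)$ is closed in the Stein lamination $X\times D$. Choose $\chi$ equal to 1 near it, with support in $\Phi^{-1}(D)\times D$. Given $c$, solve $\bar\partial v=c\,\bar\partial\chi/(\zeta-\Phi)$ and put $\tilde c=\chi c-(\zeta-\Phi)v$. This proves surjectivity, and openness follows from the open mapping theorem. ∎

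We note a consequence of (b) and compactness. Given an open covering of a compact set $L$, there are $\Phi\in\mathcal O(X)^N$ and $\delta>0$ such that every subset of $L$ whose image has diameter at most $\delta$ lies in a member of the covering. We call such a map *fine* for the covering.

## 4. Tubes and gluing.

We construct Stein neighborhoods by Demailly's method [Dem]. The Levi form is denoted by $\operatorname{Lev}$.

**4.1 Lemma.** *Let $x$ be a holomorphic map from a complex manifold to $\mathbb C^n$. Let $\theta=\sum_i\chi_i(x)^2|g_i|^2$, where the $\chi_i$ are finitely many smooth real functions with compact support and $g_i$ is a holomorphic vector function defined near $x^{-1}(\operatorname{supp}\chi_i)$. Put $\Lambda=\sum|g_i|^2$, summing over the indices with $x\in\operatorname{supp}\chi_i$. Then*
$$\operatorname{Lev}\theta\ge\tfrac12\sum_i\chi_i^2|\partial g_i|^2-C\Lambda|dx|^2,\qquad \operatorname{Lev}\log\theta\ge-C\frac{\Lambda}{\theta}|dx|^2,$$
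*the second inequality holding where $\theta>0$. The constant $C$ depends only on the $\mathcal C^2$ norms of the $\chi_i$.*

*Proof.* Fix a point over $x_0$. Let $g$ be the holomorphic map with components
$$\bigl(\chi_i(x_0)+2\,\partial\chi_i(x_0)(x-x_0)\bigr)g_i.$$
By Taylor's formula, $\theta\ge|g|^2-C|x-x_0|^2\sum|g_i|^2$ near the point, with equality at the point. Thus at the point $\theta$ and $|g|^2$ have the same value and differential, and $\operatorname{Lev}\theta\ge|\partial g|^2-C\Lambda|dx|^2$.

The first inequality follows from $|a+b|^2\ge\frac12|a|^2-|b|^2$. The second follows because $\log|g|^2$ is psh. ∎

**4.2 Lemma.** *Let $f$ be a holomorphic section near a P-convex set $K$. Then $f(K)$ has a Stein neighborhood in $Z$. Moreover, there are a neighborhood $\Omega$ of $K$, a ball $\Delta\subset\mathbb C^k$ centered at 0, a holomorphic map $\sigma\colon\Omega\times\Delta\to Z$ over $\Omega$, and a holomorphic subbundle $N\subset\Omega\times\mathbb C^k$, such that $\sigma(x,0)=f(x)$ and $\sigma$ maps $N\cap(\Omega\times\Delta)$ isomorphically onto an open subset of $Z$.*

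*Proof.* Choose a small relatively compact Stein neighborhood $\Omega'$ of $K$, with strongly psh exhaustion $\rho'$. Cover $f(\overline{\Omega'})$ by finitely many product charts whose fiber coordinates $w_i$ vanish exactly on the section. Choose cut-off functions $\chi_i$ on $X$, compactly supported in the bases of these charts, with $\sum\chi_i^2=1$ near $\overline{\Omega'}$.

On a small neighborhood of $f(\overline{\Omega'})$, the function $\theta=\sum\chi_i^2|w_i|^2$ is defined and the relevant $|w_i|$ are mutually comparable. By Lemma 4.1, for large $A$ the function $\theta e^{A\rho}$ is psh and $\theta+A\rho$ is strongly psh. For small $\epsilon$, the set $W=\{\theta e^{A\rho}<\epsilon\}\cap h^{-1}(\Omega')$ is therefore Stein, with exhaustion
$$\rho'+\theta+A\rho+(\epsilon-\theta e^{A\rho})^{-1}.$$

By Corollary 3.2(b), finitely many vertical holomorphic vector fields on $W$ span $VT$ near $f(K)$. Define $\sigma(x,w)$ by applying their flows successively to $f(x)$, for the times $w_1,\dots,w_k$.

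On a Stein neighborhood of $K$, let $N$ be the image of a holomorphic right inverse of $\partial_w\sigma(x,0)$. After shrinking $\Omega$ and $\Delta$, the last assertion follows from the inverse function theorem with parameters. ∎We call the image of $N\cap(\Omega\times\Delta)$ a *tube* around $f$. Its fibers are balls in vector spaces, with $f$ as the origin.

Suppose that a homotopy $f_t$ near $L$ begins at $f$, lies in the tube over $K$, and ends at a section holomorphic near $K$. For a suitable cut-off function $\chi$ equal to 1 near $K$, the sections
$$\chi\,tf_1+(1-\chi)f_t\tag{4.1}$$
form a $K$-homotopy with the same ends. It is close to $f$ on $K$ whenever $f_1$ is. We call this operation *straightening*.

The next result follows Forstnerič's method of gluing sprays [Fo1]. As in [ADG], where the idea is credited to [OAI], we glue only the central sections. Passing to the graph of $\Phi$ is Oka's device.

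**4.3 Proposition.** *Let $K\subset L$ be P-convex, and let $u=\operatorname{Re}\Phi$ with $\Phi\in\mathcal O(X)$. Write $\mathbb R=I\cup J$, where $I$ and $J$ are finite unions of closed intervals or half-lines. Assume that $L\cap u^{-1}(I)\subset K$, and put $B=L\cap u^{-1}(J)$.*

*Suppose that $B$ has a Stein neighborhood $X'$ such that, for every $k$, all deformable sections of $h^{-1}(X')\times\mathbb C^k\to X'\times\mathbb C^k$ are approximable. If a section $f$ on $(K,L)$ is deformable on $(K\cap B,B)$, then it is approximable on $(K,L)$.*

*Proof.* Take $\Omega,\sigma,N$ from Lemma 4.2. Choose P-convex neighborhoods $K^+\subset\Omega$ of $K$ and $B^+\subset X'$ of $B$ such that $f$ is deformable on $(C,B^+)$, where $C=K^+\cap B^+$. Choose a closed ball $\Delta_0\subset\Delta$ centered at 0, so small that $\nu\mapsto\sigma(x,w+\nu)$, $\nu\in N_x$, is a local isomorphism at $\nu=0$ for all $(x,w)\in K^+\times\Delta_0$.

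Write $L=\{\psi\le0\}$ with $\psi$ an exhaustion. Let $I_r$ and $J_r$ denote the open $r$-neighborhoods of $I$ and $J$. Fix $\eta>0$ such that $\Omega_1=\{\psi<2\eta\}$ satisfies
$$\Omega_1\cap u^{-1}(I_{2\eta})\subset K^+,\qquad \Omega_1\cap u^{-1}(J_{2\eta})\subset B^+.$$
Put $\Omega_2=\{\psi<\eta\}$. These choices stay fixed.

*Approximation.* Let $\mu$ be a cut-off function supported in $\Omega$ and equal to 1 near $K^+$. Put $\sigma_0(x,w)=\sigma(x,\mu(x)w)$ over $\Omega$, and $\sigma_0(x,w)=f(x)$ elsewhere. This section is deformable on $(C\times\Delta_0,B^+\times\Delta_0)$: first contract $w$ to 0, and then deform $f$.

By hypothesis there is a homotopy $\sigma_t$ from $\sigma_0$ to a section $\sigma_1$ holomorphic near $B^+\times\Delta_0$, which stays as close to $\sigma$ on $C\times\Delta_0$ as we wish. On $C\times\Delta_0$ we can then write
$$\sigma_1(x,w)=\sigma(x,w+c(x,w)),\qquad c(x,w)\in N_x,$$
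where $c$ is uniformly small, and holomorphic in the interior.

*Splitting.* Let $D=\{\zeta\in\mathbb C:\operatorname{Re}\zeta\in I_{2\eta}\cap J_{2\eta}\}$. By Corollary 3.2(e), applied on $\Omega_1\times\operatorname{int}\Delta_0$, there is a holomorphic map $\tilde c(x,w,\zeta)$ on $\Omega_1\times\operatorname{int}\Delta_0\times D$ with
$$\tilde c(x,w,\Phi(x))=c(x,w)\qquad\text{whenever }\Phi(x)\in D.$$
Since the restriction map is open, $\tilde c$ and its $w$-derivative can be made arbitrarily small on any given compact set.

Let $Q$ be an open square containing $\Phi(\overline{\Omega_2})$, and put
$$D_I=Q\cap\{\operatorname{Re}\zeta\in I_\eta\},\qquad D_J=Q\cap\{\operatorname{Re}\zeta\in J_\eta\}.$$
The sets $D_I\setminus D_J$ and $D_J\setminus D_I$ are a positive distance apart. A cut-off function and the Cauchy–Green integral in $\zeta$ therefore give bounded linear operators $S_I,S_J$ with $S_Iv-S_Jv=v$. They take bounded holomorphic maps $v$ on $\Omega_2\times(D_I\cap D_J)$ to bounded holomorphic maps on $\Omega_2\times D_I$ and $\Omega_2\times D_J$, respectively.

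If $\tilde c$ is small enough, the map $v\mapsto\tilde c(x,S_Jv,\zeta)$ is a contraction of a small ball. Its fixed point $v$ tends to zero with $\tilde c$. Put
$$a(x)=(S_Iv)(x,\Phi(x)),\qquad b(x)=(S_Jv)(x,\Phi(x)).$$
Where both are defined we have $a=b+c(x,b)$. Hence $\sigma(x,a(x))$ on $\Omega_2\cap u^{-1}(I_\eta)$ and $\sigma_1(x,b(x))$ on $\Omega_2\cap u^{-1}(J_\eta)$ fit together. They define a holomorphic section $f'$ on $\Omega_2$, which is close to $f$ on $\Omega_2\cap K^+$.

*The homotopy.* On $\Omega_2\cap u^{-1}(J_\eta)$, join $f$ to $f'$ by $\sigma_t(x,0)$ followed by $\sigma_1(x,tb(x))$. Over $K^+$ this homotopy stays close to $f$.

Apply (4.1) to it, with $f_1=f'$ and with $\chi$ equal to 1 near $K$ and supported in $\Omega_2\cap K^+$. Since $L\setminus K\subset B$, the result is defined on a neighborhood of $L$. It is the required $K$-homotopy. ∎

## 5. Submersions with sprays.

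In this section $Z\to X$ has a spray $(E,s)$. Its products with $[0,1]$, $\mathbb R^d$ and $\mathbb C^k$ then have sprays as well.

**5.1 Proposition.** *Every section on a pair $(K,L)$ of P-convex sets is approximable.*

We begin with a form of Gromov's homotopy Runge theorem [Gr1].

**5.2 Lemma.** *Every deformable section is approximable.*

*Proof.* Let $f_t$ be a $K$-homotopy such that $f_0$ is holomorphic near $L$ and $f_1$ is the given section. The same holds with $K,L$ replaced by P-convex neighborhoods $K_0\subset L_0$.

Apply Lemma 4.2 on $X\times[0,1]$ to the section $(x,t)\mapsto f_t(x)$. We obtain tubes around all $f_t$ and a number $\delta_1>0$ such that, over $K_0$, the tube around $f_t$ contains the fiberwise $\delta_1$-ball around $f_t$. We also obtain a Stein neighborhood of the image of $K_0\times[0,1]$. On it, the derivative $E\to VT$ of $s$ has a holomorphic right inverse.

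The inverse function theorem now gives a $\delta\in(0,\delta_1/2)$ with the following property. If $x\in K_0$ and $z,z'\in Z_x$ are within $\delta$ of $f_t(x)$, then
$$z'=s(\xi_t(z,z')),\qquad \xi_t(z,z')\in E_z.$$
Here $\xi_t$ is holomorphic in $(z,z')$, and the path $s(r\xi_t)$, $0\le r\le1$, stays within $\delta_1/2$ of $f_t(x)$.

Choose $0=t_0<\dots<t_l=1$ so that $d(f_t,f_{t_j})<\delta$ on $K_0$ for $t_j\le t\le t_{j+1}$. Choose P-convex sets $K_1,\dots,K_l$ containing $K$, with $K_{j+1}\subset\operatorname{int}K_j$. We show by induction that $f_{t_j}$ is approximable on $(K_j,L_0)$. This is clear for $j=0$.

Let $g$ be holomorphic near $L_0$ and joined to $f_{t_j}$ by a homotopy which stays within $\delta$ of $f_{t_j}$ on $K_j$. Then $\xi=\xi_{t_j}(g,f_{t_{j+1}})$ is a holomorphic section of $g^*E$ on $\operatorname{int}K_j$. By Corollary 3.2(a), approximate it on $K_{j+1}$ by a holomorphic section $\xi'$ near $L_0$. The section $g'=s(\xi')$ approximates $f_{t_{j+1}}$ on $K_{j+1}$.

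Join $f_{t_{j+1}}$ to $f_{t_j}$, then to $g$, and then to $g'$ by $s(r\xi')$. Over $K_{j+1}$ this homotopy lies in the tube around $f_{t_{j+1}}$. Straightening it completes the induction. ∎

Proposition 4.3 is now available with $X'=X$. The next lemma replaces the complexes and prisms of [FP]. Describing a continuous section by a continuous family of holomorphic germs goes back to Gromov [Gr2, §2.2].

**5.3 Lemma.** *Let $\tau$ be transverse and $K=L\cap\{\tau\le0\}$. Every section $f$ on $(K,L)$ is joined to a section holomorphic near $L$ by a homotopy which is stationary near $K$.*

*Proof.* Let $S\subset L$ be compact. A *representation* of $f$ over $S$ consists of a continuous map $e\colon X\to\mathbb R^k$ and a holomorphic section $F$ of $Z\times\mathbb R^k\to X\times\mathbb R^k$ near the graph of $e|_S$. Regarding $F$ as a map to $Z$, we require that $f(x)=F(x,e(x))$ near $S$, and that $F(x,p)=f(x)$ near the part of the graph over $S\cap K$.

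*Step 1: $f$ has a representation over $L$.* Over a small compact neighborhood of $K$ in $L$, take $k=0$ and $F=f$. The rest of $L$ is covered by finitely many compact sets $S'$, disjoint from $K$, which $f$ maps into product charts. In such a chart write $f(x)=(x,e'(x))$ and take $F'(x,p')=(x,p')$.

We add these sets one at a time. Let $(e,F)$ be a representation over $S\supset K$. Choose open sets $U\supset S$ and $U'\supset S'$ on which the two representations hold, with $U'\cap K=\emptyset$ and $f(U')$ in the chart. Choose a continuous $\chi\colon X\to[0,1]$ which is 0 near $S\setminus U'$ and 1 near $S'\setminus U$. Put $e''=(e,e',\chi)$ and
$$F''(x,p,p',c)=\begin{cases}F(x,p),&c\le\frac13,\\ (2-3c)F(x,p)+(3c-1)F'(x,p'),&\frac13\le c\le\frac23,\\ F'(x,p'),&c\ge\frac23.\end{cases}$$
The middle line is computed in the chart. It makes sense near the graph of $e''$, because a point of $S\cup S'$ with $0<\chi<1$ lies in $U\cap U'$, where both terms are close to $f(x)$. Thus $(e'',F'')$ is a representation over $S\cup S'$.

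*Step 2: making $e$ pluriharmonic.* By Corollary 3.2(b) and the Stone–Weierstrass theorem, $e$ can be approximated on $L$ by $q(u_1,\dots,u_d)$. Here $q$ is a real polynomial map and the $u_j$ are real parts of functions in $\mathcal O(X)$.

The homotopy $F(x,(1-t)e+t\,q(u_1,\dots,u_d))$ is stationary near $K$. Its end is represented by the map $(u_1,\dots,u_d)$ and the section $F(x,q(p))$. We may therefore assume that $e=(u_1,\dots,u_d)$, and we argue by induction on $d$. If $d=0$, then $f$ is holomorphic near $L$.

*Step 3: the case $d=1$.* Write $u=u_1$. Choose $\delta>0$ such that $F$ is defined near $\{(x,p):x\in L,\ |p-u(x)|\le\delta\}$ and equals $f(x)$ near the part of this set over $K$.

Choose points $c_1<\dots<c_l$ with spacing $\delta/2$, such that $u(L)\subset(c_1,c_l)$. Let $J=\bigcup_i[c_i-\delta/8,c_i+\delta/8]$, and let $I$ be the closure of its complement. Choose a continuous function $\vartheta$ which is locally constant near $I$ and satisfies $|\vartheta(p)-p|\le\delta$ on $[c_1,c_l]$.

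Linear interpolation between $u$ and $\vartheta(u)$ deforms $f$ into $g(x)=F(x,\vartheta(u(x)))$, without changing it near $K$. The section $g$ is holomorphic near
$$K_1=K\cup(L\cap u^{-1}(I)),$$
which is P-convex by (C2) and (C3).

The set $B=L\cap u^{-1}(J)$ is a disjoint union of slabs. Near the $i$-th slab consider
$$F\bigl(x,(1-t)\vartheta(u(x))+tc_i\bigr).$$
This is a $(K_1\cap B)$-homotopy from $g$ to a holomorphic section. By Proposition 4.3, $g$ is approximable on $(K_1,L)$. By (C4), the resulting homotopy can be made stationary near $K$.

*Step 4: the induction.* Let $d>1$ and $u'=(u_1,\dots,u_{d-1})$. In $X\times\mathbb R^{d-1}$, let $L'$ be the graph of $u'|_L$. It is P-convex, since the functions $|p_j-u_j(x)|$ are psh. Put $K'=L'\cap\{\tau\le0\}$.

The section $(x,p')\mapsto F(x,p',u_d(x))$ on $(K',L')$ is represented by the single function $u_d$. By Step 3 it is homotopic to a section $F_1$ holomorphic near $L'$, by a homotopy stationary near $K'$.

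Substitute $p'=u'(x)$ in this homotopy. It deforms $f$, without change near $K$, into a section represented by $(u',F_1)$. The induction hypothesis applies. ∎

*Proof of Proposition 5.1.* By Lemma 5.3 with $\tau\equiv1$, there is a homotopy $f_t$ near $L$ from the given section $f$ to a holomorphic one. We may assume that it is constant for $t$ near 0 and near 1.

Apply Lemma 5.3 on $X\times[0,1]$, with the compact set $K\times[0,1]$ and $\tau=t(1-t)$. We obtain sections $f_{t,r}$ $(0\le r\le1)$ near $K$ such that $f_{t,0}=f_t$, all $f_{t,1}$ are holomorphic on a fixed neighborhood of $K$, and $f_{t,r}=f_t$ for $t=0,1$.

Let $\chi$ be a cut-off function equal to 1 near $K$, with sufficiently small support. Then $f_{t,\chi(x)}(x)$, extended by $f_t$, is a $K$-homotopy. Thus $f$ is deformable, and Lemma 5.2 applies. ∎

## 6. Maps to Oka manifolds.

We use the following theorem of Forstnerič ([Fo1]; [Fo2, Theorem 5.4.4]).

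*Let $Y$ be Oka, $U$ a Stein manifold, and $C\subset U$ a compact $\mathcal O(U)$-convex set. A continuous map $U\to Y$ which is holomorphic near $C$ is homotopic to a holomorphic map. The homotopy can be chosen to consist of maps which are holomorphic on a fixed neighborhood of $C$ and arbitrarily close to the given map on $C$.*

**6.1 Proposition.** *If $Z=X\times Y$ with $Y$ Oka, every section on a pair $(K,L)$ of P-convex sets is approximable.*

The reduction to finite dimension follows the pattern of the Oka principle for Banach algebras [Tay]. Its first step is the argument of Arens and Calderón [AC].

**6.2 Lemma.** *Let $K$ be P-convex, $\Phi\in\mathcal O(X)^N$, and $V$ an open neighborhood of $\Phi(K)$. There is a $\Phi'\in\mathcal O(X)^M$ such that the polynomial hull of $(\Phi,\Phi')(K)$ lies in $V\times\mathbb C^M$.*

*Proof.* For $a\notin V$, take $g_1,\dots,g_N$ from Corollary 3.2(d). The inequality $|1-\sum(\zeta_j-a_j)w_j|<1/2$ holds on $(\Phi,g)(K)$, and hence on its hull. The projection of this hull to $\mathbb C^N$ is compact and omits $a$, so it omits a neighborhood of $a$.

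Finitely many such neighborhoods cover the part of the hull of $\Phi(K)$ which lies outside $V$. Let $\Phi'$ consist of all the corresponding functions $g_j$. ∎

The next lemma is an analogue of Poletsky's theorem on Stein neighborhoods of graphs [Pol].

**6.3 Lemma.** *Let $f$ be a holomorphic map from a neighborhood of a P-convex set $K$ to any complex manifold $Y$. Then $f=F\circ\Theta$ near $K$, where $\Theta$ is a holomorphic map from a neighborhood of $K$ to some $\mathbb C^M$, and $F$ is a holomorphic map to $Y$ from a neighborhood of $\Theta(K)$.*

*Proof.* Using a fine map $\Phi_0\in\mathcal O(X)^d$, choose finitely many balls $B_i'\Subset B_i\subset\mathbb C^d$ with two properties. The $B_i'$ cover $\Phi_0(K)$, and $f$ maps the P-convex set $K_i=K\cap\Phi_0^{-1}(\bar B_i)$ into a coordinate chart $(Y_i,\kappa_i)$. Choose smooth functions $\chi_i$ supported in $B_i'$, with $\sum\chi_i^2=1$ near $\Phi_0(K)$.

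There are constants $r>0$, $\lambda\ge1$ and compact sets $Y_j'\subset Y_j$ with the following property. If $x\in K_i\cap K_j$, $y\in Y_i$ and $|\kappa_i(y)-\kappa_i(f(x))|\le r$, then
$$y\in Y_j',\qquad |\kappa_j(y)-\kappa_j(f(x))|\le\lambda\,|\kappa_i(y)-\kappa_i(f(x))|.\tag{6.1}$$

Let $\epsilon<r/4$ be a small number, to be fixed below. We require that the $2\epsilon$-neighborhood of $B_i'$ lie in $B_i$, and that $\sum\chi_i^2=1$ on the $\epsilon$-neighborhood of $\Phi_0(K)$.

Approximate $\kappa_i\circ f$ within $\epsilon$ on $K_i$ by a global holomorphic map $\Phi_i$, and put $\Phi=(\Phi_0,\Phi_1,\dots)$. By Lemma 6.2, enlarge $\Phi$ to a map $\Psi$ such that the hull of $\Psi(K)$ projects into the $\epsilon$-neighborhood of $\Phi(K)$. Choose a Stein neighborhood $U$ of this hull with the same property. Write points of $U$ as $p=(\zeta,w_1,w_2,\dots,w')$.

Let $W_0\subset U\times Y$ be the open set of pairs $(p,y)$ such that $y\in Y_i$ whenever $\zeta\in\bar B_i'$. On $W_0$ put
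$$\theta(p,y)=\sum_i\chi_i(\zeta)^2|\kappa_i(y)-w_i|^2.$$

Suppose that $\sqrt\theta\le r/2$ at $(p,y)$. Choose $x\in K$ with $\Phi(x)$ within $\epsilon$ of the projection of $p$. For each $j$ with $\operatorname{dist}(\zeta,B_j')<\epsilon$ we have $x\in K_j$ and $|w_j-\kappa_j(f(x))|<2\epsilon$. Some index $i$ with $\chi_i(\zeta)\ne0$ satisfies $|\kappa_i(y)-w_i|\le\sqrt\theta$. By (6.1), all these $j$ satisfy
$$y\in Y_j',\qquad |\kappa_j(y)-w_j|\le\lambda(\sqrt\theta+2\epsilon)+2\epsilon.\tag{6.2}$$

If $\sqrt\theta>\epsilon$, the right side is at most $5\lambda\sqrt\theta$. By Lemma 4.1 there is a constant $A>0$, independent of $\epsilon$, such that $v=\theta e^{A|\zeta|^2}$ is psh where $\epsilon<\sqrt\theta<r/2$. Now fix $\epsilon$ so that $\epsilon^2e^{A|\zeta|^2}<r^2/8$ on $\bigcup B_i$.

Put $W=\{v<r^2/4\}\subset W_0$. On $W$ the function $\tilde v=\max(v,r^2/8)$ is psh. For large $A'$, the function $\theta+A'|p|^2$ is strongly psh on $W$, by Lemma 4.1. By (6.2), the set $\{v\le c\}$ is compact over each compact subset of $U$, for every $c<r^2/4$.

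Let $\rho_U$ be a psh exhaustion of $U$. Then
$$\rho_U+\theta+A'|p|^2+(r^2/4-\tilde v)^{-1}$$
is a continuous strongly psh exhaustion of $W$, so $W$ is a Stein manifold. It contains $(\Psi,f)(K)$, since $\theta<\epsilon^2$ there.

Embed $W$ properly in some $\mathbb C^M$, and take a holomorphic retraction of a neighborhood onto $W$ [Fo2, §3.3]. Let $\Theta$ be $(\Psi,f)$ followed by the embedding. Let $F$ be the retraction followed by the projection to $Y$. ∎

*Proof of Proposition 6.1.* Write $f=F\circ\Theta$ near $K$ as in Lemma 6.3. Approximate $\Theta$ near $K$ by a global holomorphic map, interpolate linearly and cut off. After this arbitrarily small $K$-homotopy, we may assume that $\Theta$ is globally defined and that $f=F\circ\Theta$ on an open set $\Omega\supset K$.

Embed $Y$ smoothly in some $\mathbb R^k$, with a retraction $\pi$ of an open neighborhood onto $Y$. Enlarge $\Theta$ to a map $\Phi\in\mathcal O(X)^N$ such that $\Phi(K)\cap\Phi(L\setminus\Omega)=\emptyset$, and such that $q\circ\Phi$ is very close to $f$ on $L$ for some real polynomial map $q$. Regard $F$ as a function on an open subset of $\mathbb C^N$.

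Choose a cut-off function $\beta$ on $\mathbb C^N$ which equals 1 on an open set $V_K\supset\Phi(K)$. Its support should lie in the domain of $F$ and miss $\Phi(L\setminus\Omega)$. Put $e=\beta F+(1-\beta)q$. Then $e\circ\Phi$ equals $f$ near $K$ and is close to $f$ on $L$.

Thus $F_0=\pi\circ e$ is defined on an open set $V_L\supset\Phi(L)$ and is holomorphic on $V_K$. The homotopy $\pi((1-t)f+t\,e\circ\Phi)$ joins $f$ to $F_0\circ\Phi$ and is stationary near $K$.

Apply Lemma 6.2 to both $K$ and $L$. We obtain an enlargement $\Psi$ of $\Phi$ such that the hulls of $\Psi(K)$ and $\Psi(L)$ project into $V_K$ and $V_L$, respectively. Let $C$ be the first hull, and let $U$ be a Stein neighborhood of the second which projects into $V_L$.

Forstnerič's theorem, applied to $F_0$ on $U$, gives a homotopy $F_t$. Then $F_t\circ\Psi$ is the required $K$-homotopy. ∎

## 7. Proof of Theorem 1.7.

We first show that *every section $f$ on a pair $(K,L)$ of P-convex sets is approximable*. We use small caps in place of the pseudoconvex bumps of Henkin and Leiterer [HL]. No Morse theory is needed.

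Let $f$ be holomorphic on the open set $\Omega\supset K$. For each $x\in L\setminus\Omega$, Corollary 3.2(b) and (d) give a function $g\in\mathcal O(X)$ with $g(x)=1$ and $|g|<1/2$ on $K$. Take high powers of finitely many of the functions $3g/2$, and append a small multiple of a fine map.

We obtain $\Phi\in\mathcal O(X)^N$ and $\delta>0$ with three properties:

- $|\Phi|\le1$ on $K$;
- $|\Phi|>2$ on $L\setminus\Omega$;
- every subset of $L$ whose image has diameter at most $\delta$ lies in an open set $U$ as in Theorem 1.3.

Begin with a closed ball of radius $R\ge2$, centered at 0 and containing $\Phi(L)$. Fix $\eta\in(0,1)$ with $2\sqrt{2R\eta}\le\delta$.

Suppose that a compact convex set lies in the ball of radius $r\in[2,R]$. Cut it successively by the half-spaces $\{\operatorname{Re}\langle\zeta,\nu\rangle\le r-\eta\}$, where $\nu$ runs through a sufficiently dense finite subset of the unit sphere. Each removed cap has diameter at most $\delta$. No point of the unit ball is removed, and the resulting set lies in the ball of radius $r-\eta/2$.

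After finitely many such rounds we reach a set inside the ball of radius 2. Take preimages in $L$ and reverse the order. We obtain P-convex sets
$$K\subset L_0\subset L_1\subset\dots\subset L_l=L,\qquad L_0\subset\Omega,\qquad L_j=L_{j+1}\cap\{u_j\le a_j\},$$
where each $u_j$ is the real part of a holomorphic function.

Each cap $B_j=L_{j+1}\cap\{u_j\ge a_j\}$ has a Stein neighborhood $X'$ over which $Z$ has a spray or is a product with an Oka manifold. By Propositions 5.1 and 6.1, all sections over $X'\times\mathbb C^k$, on any pair of P-convex sets, are approximable.

Proposition 4.3, with $I=(-\infty,a_j]$ and $J=[a_j,\infty)$, now shows that every section on $(L_j,L_{j+1})$ is approximable. Applying this $l$ times proves the assertion.

We turn to the theorem. Let $K_0$ be a P-convex neighborhood of $K$ near which $f$ is holomorphic. Choose sublevel sets $K_1\subset K_2\subset\cdots$ of $\rho$ which contain $K_0$ and whose interiors cover $X$. We construct continuous sections $f^j$ on $X$, with $f^0=f$, such that $f^j$ is holomorphic near $K_j$ and on $\{\tau<2^{-j}\}$.

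Given $f^j$, put
$$K'=K_j\cup\bigl(K_{j+1}\cap\{\tau\le2^{-j-1}\}\bigr).$$
This set is P-convex by (C3), and $f^j$ is holomorphic near it. Hence there is a $K'$-homotopy from $f^j$ to a section holomorphic near $K_{j+1}$, which moves points over $K'$ by less than $2^{-j-1}\epsilon$.

Extend the homotopy to $X$. By (C4), make it stationary on $\{\tau\le2^{-j-1}\}$. Let $f^{j+1}$ be its end.

Since $d$ is complete, the sections $f^j$ converge uniformly on compact sets to a holomorphic section $f_1$. Run the $j$-th homotopy during the time interval $[1-2^{-j},1-2^{-j-1}]$. The same estimates show that the concatenation extends continuously to $t=1$, with value $f_1$.

This homotopy is stationary on $\{\tau\le0\}$, is holomorphic on $\operatorname{int}K_0$, and stays within $\epsilon$ of $f$ on $K$. This proves Theorem 1.7. ∎

## References.

[AC] R. Arens, A. P. Calderón: Analytic functions of several Banach algebra elements. Ann. of Math. **62**, 204–216 (1955).

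[ADG] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie: A local approximation characterization of Oka manifolds. arXiv:2610.10475 (2026).

[BK] A. Brudnyi, D. Kinzebulatov: Towards Oka–Cartan theory for algebras of holomorphic functions on coverings of Stein manifolds I. Rev. Mat. Iberoam. **31** (2015).

[Dem] J.-P. Demailly: Cohomology of $q$-convex spaces in top degrees. Math. Z. **204**, 283–295 (1990).

[Der] B. Deroin: Laminations dans les espaces projectifs complexes. J. Inst. Math. Jussieu **7**, 67–91 (2008).

[Fo1] F. Forstnerič: Runge approximation on convex sets implies the Oka property. Ann. of Math. **163**, 689–707 (2006).

[Fo2] F. Forstnerič: Stein manifolds and holomorphic mappings, 2nd ed. Springer, Cham, 2017.

[Fo3] F. Forstnerič: Runge and Mergelyan theorems on families of open Riemann surfaces. Preprint, 2024.

[FP] F. Forstnerič, J. Prezelj: Oka's principle for holomorphic submersions with sprays. Math. Ann. **322**, 633–666 (2002).

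[FS] F. Forstnerič, Á. E. Sigurðardóttir: The Oka principle for tame families of Stein manifolds. Preprint, 2025.

[GT] G. Gigante, G. Tomassini: Foliations with complex leaves. Differential Geom. Appl. **5**, 33–49 (1995).

[Gra] H. Grauert: Analytische Faserungen über holomorph-vollständigen Räumen. Math. Ann. **135**, 263–273 (1958).

[Gr1] M. Gromov: Oka's principle for holomorphic sections of elliptic bundles. J. Amer. Math. Soc. **2**, 851–897 (1989).

[Gr2] M. Gromov: Partial differential relations. Springer, Berlin, 1986.

[Gr3] M. Gromov: Topological invariants of dynamical systems and spaces of holomorphic maps I. Math. Phys. Anal. Geom. **2**, 323–415 (1999).

[HL] G. Henkin, J. Leiterer: The Oka–Grauert principle without induction over the base dimension. Math. Ann. **311**, 71–93 (1998).

[Hör] L. Hörmander: An introduction to complex analysis in several variables, 3rd ed. North-Holland, Amsterdam, 1990.

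[MS] C. C. Moore, C. Schochet: Global analysis on foliated spaces, 2nd ed. Cambridge University Press, 2006.

[MT] S. Mongodi, G. Tomassini: Oka principle for Levi flat manifolds. Boll. Unione Mat. Ital. **12** (2019).

[OAI] OpenAI: Every complex K3 surface is Oka. Preprint, 2026.

[Oka] K. Oka: Sur les fonctions analytiques de plusieurs variables. III: Deuxième problème de Cousin. J. Sci. Hiroshima Univ. **9**, 7–19 (1939).

[OS] T. Ohsawa, N. Sibony: Kähler identity on Levi flat manifolds and application to the embedding. Nagoya Math. J. **158**, 87–93 (2000).

[Pol] E. A. Poletsky: Stein neighborhoods of graphs of holomorphic mappings. J. Reine Angew. Math. **684**, 187–198 (2013).

[Tay] J. L. Taylor: Topological invariants of the maximal ideal space of a Banach algebra. Adv. Math. **19**, 149–206 (1976).
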